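\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\vr}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\De}{\,\mathrm d}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\osc}{osc}

\title{\textbf{Extremes of convex random interfaces}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We remove the Gaussian assumption from the Gumbel criterion of Chiarini, Cipriani and Hazra. It suffices that the Hessian of the Hamiltonian be comparable with that of a Gaussian field satisfying Berman's condition. For the infinite volume gradient model in $d\ge3$ we go further: the maximum is asymptotically Gumbel, and the extremal process asymptotically Poisson, for \emph{every} even convex potential. Flat pieces, kinks and hard-core constraints are allowed. As part of the proof we show that all these models are localised, including the uniformly random Lipschitz function.
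\end{abstract}

\section{Introduction}

Above the critical dimension, the highest points of a random interface should behave like those of a family of independent variables. Chiarini, Cipriani and Hazra proved this for the discrete Gaussian free field \cite{CCHa}. In \cite{CCH} they gave a general criterion which also covers the Gaussian membrane, massive and fractional fields. Their argument rests on Gaussian conditioning, and in \cite[Remark 3]{CCH} they ask for an extension to non-Gaussian fields, mentioning convex potentials. The purpose of this article is to give such an extension.

For stationary Gaussian fields the natural hypothesis is Berman's condition $g(x)\log\|x\|\to0$ on the covariance \cite{Ber,Choi}, which is weaker than the criterion of \cite{CCH}. The limit law changes as soon as this product has a positive limit \cite{MY}; see \cite{LM} for recent work on slower decay. For non-Gaussian interfaces much less is available. The leading order of the maximum is known for uniformly convex gradient models in $d=2$ \cite{BW}. In higher dimension there are tail bounds and results on its order of magnitude \cite{MP,Sel}. We know of no earlier limit law for the maximum of a supercritical non-Gaussian gradient or membrane model.

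For general convex potentials there is a more basic obstacle. Brascamp, Lieb and Lebowitz \cite{BLL} proved that the gradient model in $d\ge3$ has bounded fluctuations when the potential $U$ is uniformly convex, and conjectured this much more generally. It was later proved for $U(t)=|t|$ \cite{BFL}, for convex $U$ with $U''>0$ almost everywhere \cite{MP}, for a class of superquadratic degenerate potentials \cite{Dar}, and under lower bounds on $U'$ \cite{Sel,BCS}. To our knowledge the general convex case has remained open, in particular for the hammock potential, which is $0$ on $[-1,1]$ and $+\infty$ elsewhere. We settle it for periodic boundary conditions, and then determine the extremes of the resulting infinite volume measures.

\paragraph{Outline of the article} Section~\ref{sec:results} contains the statements and Section~\ref{sec:examples} the models to which they apply. The general criterion is proved in Section~\ref{sec:criterion}. Section~\ref{sec:gradient} treats the gradient model with an arbitrary convex potential.

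\subsection{Extremes of non-Gaussian fields}\label{sec:results}

Let $V_N:=[0,n-1]^d\cap\Z^d$, where $N=n^d$. Consider a stationary field $(\vr_x)_{x\in\Z^d}$ such that $\vr_0$ has a log-concave density $\rho$. Define the centering and scaling by
\begin{equation}\label{eq:cs}
\bP(\vr_0>b_N)=\frac1N,\qquad a_N:=\frac1{N\rho(b_N)}.
\end{equation}
We say that the field \emph{has Poisson extremes} if
\[
\lim_{N\to\infty}\bP\Big(\frac{\max_{x\in V_N}\vr_x-b_N}{a_N}\le z\Big)=\exp(-e^{-z})\quad\text{uniformly in }z\in\R,
\]
and if the point process $\Pi_n$ with atoms $(x/n,(\vr_x-b_N)/a_N)$, $x\in V_N$, converges in law, for the vague topology on $[0,1]^d\times(-\infty,\infty]$, to the Poisson process of intensity $\mathrm dt\otimes e^{-z}\mathrm dz$.

The first result needs neither stationarity nor a lattice.

\begin{theorem}\label{thm:criterion}
For each $N$ let $I_N$ be a set of at most $N$ sites and let $\vr_x=\langle v_x,\xi\rangle$, $x\in I_N$. Here the $v_x$ are nonzero vectors in a finite-dimensional Euclidean space, and $\xi$ has density $e^{-H}$ on that space. Put $r_N(x,y):=\langle v_x,v_y\rangle/(|v_x||v_y|)$. Assume the following, with $\Lambda,\kappa>0$ independent of $N$.
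\begin{enumerate}
\item[\rm(B1)] $\Lambda^{-1}\mathrm{Id}\le\nabla^2H\le\Lambda\,\mathrm{Id}$ in the sense of distributions.
\item[\rm(B2)] $|r_N(x,y)|\le1-\kappa$ for $x\ne y$.
\item[\rm(B3)] For every $\eps>0$, $\max_x\#\{y:|r_N(x,y)|>\eps/\log N\}=N^{o(1)}$.
\end{enumerate}
Let $u_x$ be levels such that $p_x:=\bP(\vr_x>u_x)$ satisfy $\sum_xp_x=O(1)$ and $\max_xp_x\le N^{-\gamma}$ for some fixed $\gamma>0$. Let each $A_x\subset(u_x,\infty)$ be a union of a bounded number of intervals, and let $W:=\#\{x:\vr_x\in A_x\}$. Then the total variation distance between the law of $W$ and the Poisson law of mean $\bE W$ tends to zero.
\end{theorem}

\begin{corollary}\label{cor:stationary}
Let $g$ be a stationary covariance with $g(0)>0$ and $g(x)\log\|x\|\to0$. Let $\vr$ be a stationary field whose restriction to each $V_N$ has a representation as in Theorem~\ref{thm:criterion}, satisfying {\rm(B1)} and $\langle v_x,v_y\rangle=g(x-y)$. Then $\vr$ has Poisson extremes.
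\end{corollary}

\begin{remark}
The decay condition cannot be relaxed to $g(x)=O(1/\log\|x\|)$, by \cite{MY}. The upper bound in (B1) cannot be dropped from the corollary either: independent Gaussians conditioned to lie in $[-1,1]$ have a Weibull limit.
\end{remark}

For the gradient model, however, both bounds in (B1) are unnecessary. Call $U:\R\to[0,\infty]$ \emph{admissible} if it is even and convex, $U(0)=0$ and $0<\int e^{-U}<\infty$. By rescaling the heights we always arrange that $\sup\{t:U(t)\le1\}=1$. For $m\ge2$ let $\T_m:=(\Z/2m\Z)^d$, and let $\bP_m$ be the probability measure on $\{\vr\in\R^{\T_m}:\sum_x\vr_x=0\}$ with density proportional to
\[
\exp\Big(-\sum_{x\sim y}U(\vr_x-\vr_y)\Big),
\]
each edge being counted once. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $d\ge3$ and let $U$ be admissible. The measures $\bP_m$, extended periodically, are tight on $\R^{\Z^d}$. Every weak limit point $\bP$ as $m\to\infty$ is a stationary Gibbs measure for $U$ and has Poisson extremes.
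\end{theorem}

The tightness comes from the next theorem. Let $\Psi(k)\ge1$ be the supremum of the Poincar\'e constants of isotropic log-concave measures in dimension at most $k$. Klartag \cite[Theorem 1.2]{K23} proved that
\begin{equation}\label{eq:klartag}
\Psi(k)\le C\log(k+1).
\end{equation}
Write $B_r:=[-r,r]^d\cap\Z^d$, and use the same symbol for its image in $\T_m$. Put $2_*:=2d/(d+2)$.

\begin{theorem}\label{thm:loc}
Let $d\ge3$, let $U$ be admissible and let $r\ge1$. For every function $h$ on the edges of $B_r\subset\T_m$,
\begin{equation}\label{eq:IR}
\Var_m\langle h,\nabla\vr\rangle\le\exp\Big(C\log^{d+1}\big(2\Psi((4r+1)^d)\big)\Big)\|h\|_2^2,
\end{equation}
where $C$ depends only on $d$. Consequently, for every $\eps>0$ and every $f$ supported in $B_r$,
\begin{equation}\label{eq:heights}
\Var_m\langle f,\vr\rangle\le C(d,\eps)\,r^{\eps}\|f\|_{2_*}^2.
\end{equation}
In particular $\sup_m\Var_m\vr_0<\infty$.
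\end{theorem}

\begin{remark}
The Kannan--Lov\'asz--Simonovits conjecture states that $\Psi$ is bounded. Proofs have recently appeared as preprints, see \cite{BKL,BK}. With that result \eqref{eq:IR} becomes $\Var_m\langle h,\nabla\vr\rangle\le C(d)\|h\|_2^2$, the bound satisfied by the free field. Our proofs use only \eqref{eq:klartag}.
\end{remark}

\begin{remark}[What is left open]
Theorem~\ref{thm:main} concerns zero tilt and infinite volume. We do not treat general convex potentials with Dirichlet boundary conditions. For uniformly convex models in a box, Theorem~\ref{thm:criterion} shows that the extremes in the bulk are those of independent variables with the same marginals, but we do not compare these marginals with the infinite volume ones.
\end{remark}

The proofs rest on three ideas.
\begin{itemize}
\item[$\spadesuit$] Under (B1), the rest of the field hardly notices whether a site is at an extreme level or slightly below it. At the lower level there are many sites, and their number is concentrated.
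\item[$\spadesuit$] A convex potential has curvature somewhere, and with high probability a local move of the field brings a given edge there. Bochner's formula turns this into a variance bound, and \eqref{eq:klartag} absorbs the exceptional edges.
\item[$\spadesuit$] Conditioning on one high point costs entropy $\log N$. It therefore moves the field very little on some sphere of polylogarithmic radius, and the Markov property decouples the point from the outside.
\end{itemize}
The Stein--Chen scheme in the last step is that of \cite{CCH}. Our use of Bochner's formula follows Klartag \cite{K09,K23}. Log-concavity was exploited for degenerate interfaces in \cite{MP}, and the principle that fluctuations restore ellipticity appears, in dynamical form, in \cite{Dar}.

\section{Examples}\label{sec:examples}

\subsection{Gaussian fields}
Take $H(\xi)=|\xi|^2/2$ up to a constant. Corollary~\ref{cor:stationary} is then Berman's theorem for fields, which is known. Let us check that Theorem~\ref{thm:criterion} contains the criterion of \cite{CCH}, whose assumptions are called (A1)--(A3) there.

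Let $\mu_x$ be the conditional expectation of $\vr_x$ given the field at distance greater than $s_N$ from $x$. Assumption (A3) gives $s_N=o(n)$ and $\Var\mu_x=o((\log N)^{-2})$ in the bulk. For bulk sites with $\|x-y\|>s_N$ we get
\[
\Cov(\vr_x,\vr_y)=\Cov(\mu_x,\vr_y)=o(1/\log N).
\]
By (A2), the finite and infinite volume covariances differ by $o(1/\log N)$ in the bulk. Taking $\|x-y\|$ of order $n$ gives Berman's condition, and (B2), (B3) follow in the bulk for both measures. By (A2) again, a boundary layer of relative width $\delta$ contains on average $O(\delta)$ extreme points. Letting $\delta\to0$ gives the conclusions of \cite{CCH}.

\subsection{Uniformly convex interfaces}
Consider a finite volume Hamiltonian $\sum_iU_i(\ell_i(\vr))$, where the $\ell_i$ are linear forms and the $U_i$ are even with $\Lambda^{-1}\le U_i''\le\Lambda$. For the Euclidean norm $(\sum_i\ell_i^2)^{1/2}$, condition (B1) holds, and $\langle v_x,v_y\rangle$ is the covariance of the Gaussian model with $U_i(t)=t^2/2$. So (B2) and (B3) are statements about the Gaussian model only.

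Condition (B1) passes to marginals. The lower bound does so by the theorem of Pr\'ekopa and Brascamp--Lieb, and the upper bound because integrals of log-convex functions are log-convex. It also passes to weak limits. Corollary~\ref{cor:stationary} thus applies to every stationary limit along which the Gaussian covariances converge to a function $g$ satisfying Berman's condition. This covers the uniformly convex versions of all four models of \cite{CCH}:
\begin{itemize}
\item[$\spadesuit$] the gradient model in $d\ge3$, where $g(x)\asymp\|x\|^{2-d}$;
\item[$\spadesuit$] the membrane model $\sum_xU(\Delta\vr_x)$ in $d\ge5$ (see \cite{Tho}), where $g(x)\asymp\|x\|^{4-d}$;
\item[$\spadesuit$] the massive model in $d\ge1$, where $g$ decays exponentially;
\item[$\spadesuit$] the fractional model of index $s<\min\{2,d\}$, where $g(x)\asymp\|x\|^{s-d}$.
\end{itemize}
No correlation inequality or random walk representation is needed.

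\subsection{Degenerate gradient models}
Theorem~\ref{thm:main} applies to the solid-on-solid potential $|t|$, to $|t|^p$ for all $p>1$, to $t^2+t^4$, and to $(|t|-1)_+$. It also applies to the hammock potential, for which $\vr$ is a uniformly random real-valued $1$-Lipschitz function. This last model is delocalised in $d=2$ \cite{MiP}.

\section{Proof of the general criterion}\label{sec:criterion}

\subsection{Reminder on the Stein--Chen method and on log-concavity}

Let $W=\sum_xX_x$ be a sum of Bernoulli variables and $\lambda=\bE W$. Its total variation distance from the Poisson law of mean $\lambda$ is at most
\begin{equation}\label{eq:stein}
\sup_{\|f\|_\infty\le1}\big|\bE[Wf(W)]-\lambda\bE f(W+1)\big|,
\end{equation}
see \cite[Chapter 1]{BHJ}. Given neighbourhoods $\mathcal N_x\ni x$, \cite[Theorem 1]{AGG} states that $|\bP(W=0)-e^{-\lambda}|\le b_1+b_2+b_3$, where
\begin{gather*}
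b_1=\sum_x\sum_{y\in\mathcal N_x}\bE X_x\,\bE X_y,\qquad b_2=\sum_x\sum_{y\in\mathcal N_x\setminus\{x\}}\bE[X_xX_y],\\
b_3=\sum_x\bE\big|\bE[X_x\mid X_y,\,y\notin\mathcal N_x]-\bE X_x\big|.
\end{gather*}
By Kallenberg's criterion \cite[Theorem 4.7]{Kal}, a stationary field has Poisson extremes provided that
\begin{equation}\label{eq:kal}
N\bP(\vr_0>b_N+a_Nz)\to e^{-z}\qquad\text{and}\qquad\bP(\Pi_n(D)=0)-e^{-\bE\Pi_n(D)}\to0
\end{equation}
for all $z$ and all finite unions $D$ of sets of the form (rectangle)${}\times(z,z']$. Uniformity in $z$ follows from continuity of the Gumbel law.

We use the following standard facts; \cite{BGVV} is a general reference.
\begin{enumerate}
\item[(L1)] Log-concavity is preserved by marginals, by weak limits and by conditioning on convex sets.
\item[(L2)] A real log-concave variable $Y$ has a log-concave distribution function and a log-concave tail. Moreover $\bP(Y\le\bE Y)\ge1/e$, $\bP(|Y|>t)\le Ce^{-ct/\bE|Y|}$ and $\bP(|Y|\le t)\le Ct/\bE|Y|$.
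\item[(L3)] A log-concave measure on $\R^k$ has Poincar\'e constant $C_P\le\Psi(k)\|\Cov\|_{\rm op}$. Every $1$-Lipschitz $f$ satisfies $\bE\exp(|f-\bE f|/\sqrt{C_P})\le C$.
\item[(L4)] If $\nabla^2H\ge\Lambda^{-1}\mathrm{Id}$, then $\bE|f-\bE f|\le C\sqrt\Lambda\,\bE|\nabla f|$ under $e^{-H}$, for Lipschitz $f$ \cite{BL}.
\item[(L5)] Let $H$ be smooth and convex, and $\mathcal L=\Delta-\nabla H\cdot\nabla$. For $g\in C_c^\infty$, Bochner's formula reads
\[
\bE(\mathcal Lg)^2=\bE\|\nabla^2g\|_{\rm HS}^2+\bE\langle\nabla^2H\,\nabla g,\nabla g\rangle.
\]
The functions $\mathcal Lg$ are dense among the centred functions of $L^2(e^{-H})$ \cite{CFM}.
\end{enumerate}

\subsection{Proof of Theorem~\ref{thm:criterion}}

Put $L=\log N$. We may assume that $|v_x|=1$ and $\bE\xi=0$. We may also discard the sites with $p_x<N^{-2}$ and, arguing along subsequences, assume that $\lambda=\bE W$ is bounded away from zero. The density $\rho_x=e^{-F_x}$ of $\vr_x$ satisfies $\Lambda^{-1}\le F_x''\le\Lambda$. Hence, uniformly in $x$,
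\begin{equation}\label{eq:slope}
F_x'(s)\asymp\sqrt L\quad\text{for }|s-u_x|\le1,\qquad\rho_x(u_x)\asymp\sqrt L\,p_x.
\end{equation}
By (B3) we can choose $\eps_N\to0$ so slowly that the sets $\mathcal N_x=\{y:|r_N(x,y)|>\eps_N/L\}$ have size $N^{o(1)}$.

\medskip\noindent\textbf{Step 1: absence of clusters.} Let $D_x=\{\vr_x>u_x-1\}$. We claim that
\begin{equation}\label{eq:nocluster}
\sum_x\sum_{y\in\mathcal N_x\setminus\{x\}}\bP(D_x\cap D_y)\le N^{-c}.
\end{equation}
Fix $x\ne y$. Put $r=r_N(x,y)$, $w=(v_y-rv_x)/(1-r^2)$ and $S=\langle\nabla H(\xi),w\rangle$. Then $\langle v_x,w\rangle=0$, $\langle v_y,w\rangle=1$ and $|w|^2\le1/\kappa$. With $K=\Lambda/\kappa$ we have $H(\xi+tw)\le H(\xi)+tS+Kt^2/2$. Hence, for every Borel set $D$ and $t\in\R$,
\[
\bE[\one_De^{-tS}]\le e^{Kt^2/2}\,\bP(\xi\in D+tw).
\]
Let $Q=F_y'(u_y-1)$ and $t=Q/(2K)$. Convexity of $F_y$ gives $\bP(D_y+tw)\le e^{-Qt}\bP(D_y)$, while $D_x-tw=D_x$. By Markov's inequality,
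\[
\bP(D_y,\,S<Q/2)\le e^{-Q^2/8K}\bP(D_y),\qquad\bP(D_x,\,S\ge Q/2)\le e^{-Q^2/8K}\bP(D_x).
\]
By \eqref{eq:slope}, $Q^2\ge cL$ and $\bP(D_x)\le N^{o(1)}p_x$. So $\bP(D_x\cap D_y)\le N^{-c}(p_x+p_y)$. The relation $y\in\mathcal N_x$ is symmetric, and \eqref{eq:nocluster} follows.

\medskip\noindent\textbf{Step 2: concentration at a lower level.} Let $h=L^{-1/4}$, and let $J_x$ be the interval with centre $u_x-h$ and radius $L^{-1/2}$. Define
\[
\psi_x(s)=c_x\big(1-\sqrt L\,|s-u_x+h|\big)_+,
\]
with $c_x$ chosen so that $\bE\psi_x(\vr_x)=q_x:=\bP(\vr_x\in A_x)$. By \eqref{eq:slope}, $\rho_x$ varies by a bounded factor on $J_x$, and $\bP(\vr_x\in J_x)\ge ce^{cL^{1/4}}p_x$. Thus
\[
c_x\bP(\vr_x\in J_x)\le Cq_x,\qquad c_x\le Ce^{-cL^{1/4}}.
\]
The function $Z=\sum_x\psi_x(\vr_x)$ has mean $\lambda$. With $Y_x=c_x\one_{\{\vr_x\in J_x\}}$,
\[
|\nabla Z|^2\le L\sum_{x,y}Y_xY_y|r_N(x,y)|\le L\sum_x\sum_{y\in\mathcal N_x}Y_xY_y+\eps_N\Big(\sum_xY_x\Big)^2.
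\]
Using \eqref{eq:nocluster} we get $\bE|\nabla Z|\le C\sqrt L\,(e^{-cL^{1/4}}+N^{-c})^{1/2}+C\sqrt{\eps_N}$. So (L4) gives
\begin{equation}\label{eq:Z}
\bE|Z-\lambda|\to0.
\end{equation}

\medskip\noindent\textbf{Step 3: coupling.} Let $\nu_s$ be the density of $\xi-\vr_xv_x$ given $\vr_x=s$. Its logarithmic derivative in $s$ is $-\langle\nabla H,v_x\rangle$ minus its mean. This function is $\Lambda$-Lipschitz, so (L4) on the hyperplane $v_x^\perp$ gives
\begin{equation}\label{eq:TV}
\|\nu_s-\nu_{s'}\|_{L^1}\le C|s-s'|.
\end{equation}
Choose a random site $X$ with $\bP(X=x)=q_x/\lambda$. Given $X=x$, let $\xi'$ have law $\bP(\cdot\mid\vr_x\in A_x)$ and let $\xi''$ have law $\psi_x(\vr_x)\bP/q_x$. Denote the corresponding fields by $\vr'$ and $\vr''$. Then $\bE[Wf(W)]=\lambda\bE f(W(\xi'))$. The law of $\xi''$ is $Z\bP/\lambda$, which by \eqref{eq:Z} is within $o(1)$ of $\bP$ in total variation.

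By \eqref{eq:slope}, $\vr'_X\le u_X+h$ with probability $1-o(1)$. By \eqref{eq:TV} we can therefore couple $\xi'$ and $\xi''$ so that, with probability $1-o(1)$, $\xi'-\xi''=sv_X$ with $|s|\le3h$. On this event $|\vr'_y-\vr''_y|\le1/L$ for $y\notin\mathcal N_X$.

Under $\bP$, the probability that some $\vr_y$ is within $1/L$ of an endpoint of $A_y$ is at most $CL^{-1/2}\sum_yp_y=o(1)$. The same then holds for $\vr''$. So the sites outside $\mathcal N_X$ contribute equally to $W(\xi')$ and $W(\xi'')$. By \eqref{eq:nocluster}, with probability $1-o(1)$ the sites of $\mathcal N_X\setminus\{X\}$ contribute to neither. The site $X$ contributes to $W(\xi')$ only. Hence $W(\xi')=W(\xi'')+1$ with probability $1-o(1)$, and \eqref{eq:stein} tends to zero.\qed

\begin{proof}[Proof of Corollary~\ref{cor:stationary}]
Condition (B3) follows from $g(x)\log\|x\|\to0$. If $|g(x)|=g(0)$ for some $x\ne0$, then $|g(jx)|=g(0)$ for all $j$, which is impossible. Since $g\to0$, this gives (B2). The second derivative of $-\log\rho$ lies between two positive constants, which implies the first limit in \eqref{eq:kal}. The second is Theorem~\ref{thm:criterion}.
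\end{proof}

\section{Proofs for the gradient model}\label{sec:gradient}

Call an admissible $U$ \emph{regular} if it is smooth, $\inf U''>0$, and its derivatives of order at least two are bounded. A regular potential has $U(1)=1$, and therefore
\[
U\le1\text{ on }[-1,1],\qquad U(t)\ge|t|\text{ for }|t|\ge1,\qquad U'(1/2)\le2,\qquad U'(1)\ge1.
\]
Every admissible $U$ is a limit of regular potentials, pointwise except at the endpoints of its domain. Indeed, one can take a Moreau envelope, mollify it, add a small quadratic term and renormalise. For fixed $m$ the torus measures then converge in total variation.

In Sections~\ref{sec:basic} and~\ref{sec:loc}, $U$ is regular and \emph{all constants depend only on $d$}. This suffices for Theorem~\ref{thm:loc}, by Fatou's lemma. We write $\eta=\nabla\vr$.

\subsection{Basic properties}\label{sec:basic}

By (L1), the density of $\eta_e$ has the form $e^{-U}k$ with $k$ log-concave. This remains true if $\bP_m$ is reweighted by a log-concave function of $\vr_0$.

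Let $T(s)=\int_s^\infty e^{-U}$. Then $1/e\le T(0)\le2$, $|T'|\le1$, and $T(s)\le e^{-s}$ for $s\ge1$. Superadditivity of $U$ on $\R_+$ gives $T(s)\le2e^{-U(s)}$ for $s\ge0$. Under $\bP_m$ the function $k$ is even, hence nonincreasing on $\R_+$, so
\begin{equation}\label{eq:edge}
\bP_m(|\eta_e|>s)\le T(s)/T(0),\qquad\bE_m\eta_e^2\le C.
\end{equation}

\begin{lemma}[Force on an edge]\label{lem:force}
Let $Y$ have density $f=e^{-U}k$ with $k>0$ log-concave, and let $J=\bE[U'(Y)_+]$. Then $\bP(Y\le1/4)\le e^{-(J-4)/8}$. In particular $J\le12$ if $\bE Y\le0$.
\end{lemma}

\begin{proof}
Let $a=f(1/2)/\bP(Y\le1/2)$, and let $b$ be the right derivative of $\log k$ at $1/2$. On $(-\infty,1/2)$ we have $(\log f)'\ge b-2$, so $a\ge b-2$. Therefore
\[
J\le2+\int_{1/2}^\infty\big((\log k)'f-f'\big)\le2+b_++f(1/2)\le4+2a.
\]
The logarithm of the distribution function is concave and has slope $a$ at $1/2$. Hence $\bP(Y\le1/4)\le e^{-a/4}$. The last assertion follows from (L2).
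\end{proof}

The next inequality is of Messager--Miracle-Sol\'e type \cite{MMS}.

\begin{lemma}[Reflection]\label{lem:reflection}
Let $f,g$ be nondecreasing and of at most exponential growth. Then $\bE_m[f(\vr_0)g(\vr_y)]$ is nonincreasing in each $|y_i|\in\{0,\dots,m\}$.
\end{lemma}

\begin{proof}
Let $0\le j<m$ and let $\sigma$ be the reflection in the plane $x_i=j+1/2$. It exchanges $\T^+=\{j-m<x_i\le j\}$, which contains $0$, with its complement. On $\T^+$ put $s=(\vr+\vr\circ\sigma)/2$ and $t=(\vr-\vr\circ\sigma)/2$. The constraint $\sum_x\vr_x=0$ involves only $s$. Given $s$, the field $t$ has Hamiltonian
\[
\sum_{e\subset\T^+}\big[U(\nabla_es+\nabla_et)+U(\nabla_es-\nabla_et)\big]+\sum_{x\in\T^+:\,x\sim\sigma x}U(2t_x).
\]
Its density is even and log-supermodular, so it satisfies the FKG inequality \cite{KR}. For $y\in\T^+$, both $f(s_0+t_0)$ and $g(s_y+t_y)-g(s_y-t_y)$ increase with $t$, and the latter has conditional mean zero. Hence $\bE_m[f(\vr_0)(g(\vr_y)-g(\vr_{\sigma y}))]\ge0$. Take $y_i=j$ and use the symmetries of the torus.
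\end{proof}

Let $\osc_w:=\max_{x,y\sim w}(\vr_x-\vr_y)$. In the next proof we integrate out non-adjacent sites, as in \cite{CD}.

\begin{lemma}[Steep vertices]\label{lem:stars}
If the vertices of $S$ are pairwise non-adjacent, then for $s\ge0$
\[
\bP_m(\osc_w>2s\text{ for all }w\in S)\le\big(C_0T(s)^{1/2}\big)^{|S|}.
\]
\end{lemma}

\begin{proof}
Let $\zeta$ be the vector of differences $\vr_x-\vr_y$ with $x,y\sim w$ and $w\in S$. It ranges over a linear space of dimension at most $2d|S|$. Its density is $k(\zeta)\prod_{w\in S}Z_w(\zeta)$, where
\[
Z_w=\int\prod_{x\sim w}e^{-U(t-\vr_x)}\De t.
\]
The functions $k$ and $Z_w$ are even and log-concave, and $Z_w(0)\ge c$. Hence $k(\zeta/2)\ge k(\zeta)$ and $Z_w(\zeta/2)\ge cZ_w(\zeta)^{1/2}$. It follows that
\[
1\ge2^{-2d|S|}\int k(\zeta/2)\prod_{w\in S}Z_w(\zeta/2)\De\zeta\ge c^{|S|}\,\bE_m\prod_{w\in S}Z_w^{-1/2}.
\]
Keeping only the highest and the lowest neighbour of $w$ gives $Z_w\le2T(\osc_w/2)$. Now apply Markov's inequality.
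\end{proof}

\subsection{Proof of Theorem~\ref{thm:loc}}\label{sec:loc}

The following lemma replaces a lower bound on $U''$. We write $\partial_w$ for the derivative in $\vr_w$, acting on functions of $\eta$.

\begin{lemma}[Local inequality]\label{lem:local}
There are $\delta_0,C_1>0$ with the following property. Let $\delta\le\delta_0$ and suppose that $\ell:=\lceil C_1\log(1/\delta)\rceil<m$. For every edge $e=(y,z)$ there is an event $G_e$ with $\bP_m(G_e^c)\le\delta$ such that, for all smooth bounded functions $F$ of $\eta$,
\[
\bE_m[F^2\one_{G_e}]\le K\,\bE_m\Big[\sum_{w\in y+B_{\ell-1}}(\partial_wF)^2+U''(\eta_e)F^2\Big],\qquad K:=e^{C\log^{d+1}(1/\delta)}.
\]
\end{lemma}

\begin{proof}
Let $D=y+B_\ell$, $D^\circ=y+B_{\ell-1}$ and $\partial D=D\setminus D^\circ$. We regard heights modulo constants. Let $\mu$ be their conditional law on $D^\circ$ given all the other heights. It depends only on the values on $\partial D$.

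Fix $\tau_0<1/e$, depending only on $d$, with $C_0\tau_0^{1/2}\le1/16$. Put $\tau=\delta^2$, and define $M_0$ and $M$ by $T(M_0)=\tau_0$ and $T(M)=\tau$. Then $M_0\le C$ and $M-M_0\ge\tau_0/2$. Also $T(M+\tau/2)\ge\tau/2$. Hence
\begin{equation}\label{eq:M}
M-M_0\ge cM,\qquad U(M+\tau/2)\le\log(4/\tau).
\end{equation}

\emph{The good event.} Let $G_e$ be the event that both of the following hold.
\begin{enumerate}
\item[(a)] The values on $\partial D$ extend to a function $\psi$ on $D$ which satisfies $|\nabla\psi|\le M$ and is constant on $\{w:\|w-y\|_1\le2\}$.
\item[(b)] $\sum_{w\in D^\circ}\Var_\mu\vr_w\le\delta^{-2}$.
\end{enumerate}
By \eqref{eq:edge}, the sum in (b) has mean at most $C\ell^{d+2}$. So (b) fails with probability at most $\delta/2$.

For (a), fix for each $x\in\partial D$ a shortest path $y=w_0,w_1,\dots$ to $x$, and put $j=\lfloor\ell/2\rfloor$. By Lemma~\ref{lem:stars}, the probability that more than half of $w_1,w_3,\dots,w_{2j-1}$ have $\osc_w>2M_0$ is at most $2^j16^{-j/2}=2^{-j}$. So, outside an event of probability $C\ell^d(2^{-j}+\tau)\le\delta/2$, this happens on none of the paths and all edges of $D$ have $|\eta|\le M$. In that case $\vr$ is $M$-Lipschitz on $D$, and by \eqref{eq:M}
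\[
|\vr_x-\vr_y|\le M\|x-y\|_1-j(M-M_0)\le M(\|x-y\|_1-2),\qquad x\in\partial D.
\]
The function equal to $\vr$ on $\partial D$ and to $\vr_y$ on $\{\|w-y\|_1\le2\}$ is then $M$-Lipschitz. McShane's extension theorem gives (a).

\emph{The inequality.} Fix boundary values in $G_e$. Let $\mathcal R$ be the set of configurations on $D^\circ$ such that
\[
|\vr_w-\psi_w|\le\frac\tau4\ \ (w\ne y,z),\qquad\Big|\frac{\vr_y+\vr_z}2-\psi_y\Big|\le\frac\tau4,\qquad|\vr_y-\vr_z|\le1.
\]
On $\mathcal R$, the edges at $y$ or $z$ have $|\eta|\le1$, and all other edges meeting $D^\circ$ have $|\eta|\le M+\tau/2$. The partition function of $\mu$ is at most $4^{|D^\circ|}$, as one sees by keeping only a spanning forest rooted in $\partial D$. So \eqref{eq:M} gives $\mu(\mathcal R)\ge\tau^{C\ell^d}$.

Decompose $\mathcal R$ into segments along which only $t=\vr_y-\vr_z\in[-1,1]$ varies. On each segment the density of $\mu$ varies by a factor at most $e^{4d}$. Since $\int_{-1}^1U''\ge2$, on each segment we have
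\[
\max F^2\le2\min F^2+4\int_{-1}^1(\partial_tF)^2\le\int_{-1}^1\big(U''F^2+4(\partial_tF)^2\big)\De t.
\]
Therefore $\mu[F^2\one_{\mathcal R}]\le C\mu[(\partial_yF)^2+(\partial_zF)^2+U''(\eta_e)F^2]$. Moreover,
\[
\mu[F^2]\le\frac C{\mu(\mathcal R)}\big(\mu[F^2\one_{\mathcal R}]+\Var_\mu F\big).
\]
By (b), (L3) and \eqref{eq:klartag}, $\Var_\mu F\le\delta^{-3}\sum_{w\in D^\circ}\mu[(\partial_wF)^2]$. Combine these bounds and integrate over $G_e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:loc}]
We may assume $r\le m$. Let $A(r)$ be the largest variance of $\langle h,\eta\rangle$ over unit vectors $h$ supported on the edges of $B_r$. By \eqref{eq:edge}, $A(r)\le Cr^d$. Covering $B_{2r}$ with translates of $B_r$ gives $A(2r)\le CA(r)$.

Put $\Psi=\Psi((4r+1)^d)$ and $\delta=c_1/\Psi$, with $c_1\le\delta_0$ to be chosen. Take $\ell$ and $K$ from Lemma~\ref{lem:local}. If $\ell\ge r$, then $A(r)\le C\ell^d$ and \eqref{eq:IR} holds. Assume from now on that $\ell<r$.

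Let $E$ be the edge set of $B_{2r}$. Let $\mathcal E\subset\R^E$ be the space of gradients, \emph{with the Euclidean norm inherited from $\R^E$}. The restriction of $\eta$ to $E$ has density $\exp(-\sum_{e\in E}U(\eta_e)-\Phi(\eta))$ on $\mathcal E$, where $\Phi$ is smooth and, by (L1), convex. By (L3) its Poincar\'e constant satisfies
\[
C_P\le\Psi A(2r)\le C\Psi A(r).
\]
Let $\mathcal L$ be the associated generator, let $g\in C_c^\infty(\mathcal E)$, and let $X=(X_e)_{e\in E}\in\mathcal E$ be the gradient of $g$. Since $\bE_m|X|^2=-\bE_m[g\mathcal Lg]$, the Poincar\'e inequality gives
\begin{equation}\label{eq:X1}
\bE_m|X|^2\le C_P\|\mathcal Lg\|_2^2.
\end{equation}
Bochner's formula gives $\sum_e\bE_m[|\nabla X_e|^2+U''(\eta_e)X_e^2]\le\|\mathcal Lg\|_2^2$. Every smooth function $F$ on $\mathcal E$ satisfies $\sum_w(\partial_wF)^2\le4d|\nabla F|^2$. Applying Lemma~\ref{lem:local} with $F=X_e$ and summing, we obtain
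\begin{equation}\label{eq:X2}
\sum_{e\subset B_r}\bE_m[X_e^2\one_{G_e}]\le4dK\|\mathcal Lg\|_2^2.
\end{equation}

Now let $h$ be a unit vector on the edges of $B_r$ and $Y=\langle h,\eta\rangle$. Integrate by parts and apply the Cauchy--Schwarz inequality with \eqref{eq:X1} and \eqref{eq:X2}:
\[
-\bE_m[Y\mathcal Lg]=\sum_eh_e\bE_m[X_e\one_{G_e}]+\sum_eh_e\bE_m[X_e\one_{G_e^c}]\le\big(\sqrt{4dK}+\sqrt{\delta C_P}\big)\|\mathcal Lg\|_2.
\]
Since $Y$ is centred, the density statement in (L5) yields
\[
\sqrt{A(r)}\le\sqrt{4dK}+\sqrt{Cc_1A(r)}.
\]
Choosing $c_1$ so that $Cc_1\le1/4$ gives $A(r)\le16dK$, which is \eqref{eq:IR}.

By \eqref{eq:klartag}, $A(r)\le C_\eps r^\eps$; we may assume $\eps<1/2$. Suppose first that $f$ is supported in $B_r$ and has sum zero. The Sobolev--Poincar\'e inequality on $B_r$ bounds $|\langle f,\vr\rangle|$ by $C\|f\|_{2_*}\|\nabla\vr\|_{\ell^2(B_r)}$ for every function $\vr$. Hence $\langle f,\vr\rangle=\langle h,\nabla\vr\rangle$ for some $h$ on the edges of $B_r$ with $\|h\|_2\le C\|f\|_{2_*}$, and \eqref{eq:heights} follows.

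For general $f$, let $\pi_r$ be the uniform probability on $B_r$ and $\sigma=\sum_xf_x$. Because $\vr$ has sum zero, we can replace $f$ by the finite sum
\[
(f-\sigma\pi_r)+\sigma\sum_{j\ge0}(\pi_{2^jr}-\pi_{2^{j+1}r}).
\]
Each term has sum zero. For the nonzero terms, H\"older's inequality gives $|\sigma|\|\pi_{2^jr}\|_{2_*}\le C2^{-j(d-2)/2}\|f\|_{2_*}$. Summing the standard deviations proves \eqref{eq:heights}.
\end{proof}

\subsection{The infinite volume measure}

Let $U$ be admissible. Tightness follows from Theorem~\ref{thm:loc}. Fix a limit point $\bP$. By a diagonal argument, $\bP$ is also the limit of torus measures with regular potentials $U_m\to U$. From now on $\bP_m$ denotes these measures, and constants may depend on $U$. The measure $\bP$ is log-concave, even, invariant under the lattice symmetries, and satisfies \eqref{eq:heights}.

To check the Gibbs property, fix a box $D$ and subtract from $\vr$ its average over $\T_m\setminus D$. This changes the field by a quantity tending to zero in probability. The new field satisfies the DLR equations for $U_m$ exactly in the interior of $D$. Its density on $\R^D$ has partial derivatives bounded in $L^1$, since $\bE_m|U_m'(\eta_e)|\le24$ by Lemma~\ref{lem:force}. These tight densities are therefore relatively compact in $L^1$, and so converge in total variation.

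By \eqref{eq:edge}, $\bP$-almost surely every gradient lies in the interior of the domain of $U$. For such boundary conditions the Gibbs kernels converge by dominated convergence. Hence $\bP$ is a Gibbs measure with absolutely continuous marginals. Lemma~\ref{lem:reflection} passes to the limit for indicator functions.

Let $\rho=e^{-F}$ be the density of $\vr_0$. Put $p(u)=\bP(\vr_0>u)$ and $Q(u)=\rho(u)/p(u)$. The function $Q=-(\log p)'$ is nondecreasing, and $a_N=1/Q(b_N)$. We use the standard fact that weakly convergent log-concave densities on $\R$ converge pointwise in the interior of the limiting support. Their Laplace transforms converge, with all derivatives, in the interior of the limiting domain. Write $L=\log N$.

\begin{lemma}[The one-site tail]\label{lem:tail}
Fix $z\in\R$ and let $u=b_N+a_Nz$. Then $Np(u)\to e^{-z}$ and $Q(u)\le CL^{2d-2}$. Moreover, either $Q(u)\to\infty$, or $Q(u)$ has a finite positive limit and $u\to\infty$.
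\end{lemma}

\begin{proof}
If some exponential moment of $\vr_0$ is infinite, then the support is unbounded and $Q$ increases to a finite positive limit. All the claims follow. So suppose that all exponential moments are finite. Let the superscript $\theta$ denote reweighting by $e^{\theta\vr_0}$, and put $\beta=1/(2d-2)$. We first show that
\begin{equation}\label{eq:tilt}
\Var^\theta\vr_0\ge c\,\theta^{2\beta-2},\qquad\theta\ge1.
\end{equation}

It suffices to prove this for $\bP_m^\theta$ with $m$ large. For $0\le r\le\theta^{2\beta}$ let $w_r=\one_{B_r}-|B_r|/|\T_m|$, so that $w_r(0)\in[1/2,1]$. Condition on $\vr$ modulo the span of the $w_r$, and write $\vr=\vr^0+\sum_rt_rw_r$. The edge boundaries $\partial_EB_r$ are disjoint, so the coordinates $t_r$ are conditionally independent. For $e\in\partial_EB_r$, let $\eta_e$ be the inner height minus the outer height. The conditional density $f_r$ of $t_r$ has logarithmic derivative
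\[
S_r=\theta w_r(0)-\sum_{e\in\partial_EB_r}U_m'(\eta_e),
\]
and $\bE_m^\theta S_r=0$. Lemma~\ref{lem:reflection} gives $\bE_m^\theta\eta_e\ge0$, so Lemma~\ref{lem:force} gives $\bE_m^\theta[U_m'(\eta_e)_-]\le12$. Therefore
\[
\bE_m^\theta\int|f_r'|=\bE_m^\theta|S_r|\le2\theta+C(r+1)^{d-1}\le C\theta.
\]
A density $f$ on $\R$ has variance at least $c\|f\|_\infty^{-2}\ge c(\int|f'|)^{-2}$. By Jensen's inequality each $t_r$ contributes at least $c\theta^{-2}$ to the mean conditional variance of $\vr_0$. Summing over $r$ gives \eqref{eq:tilt}.

Let $F'$ be the right derivative, equal to $+\infty$ from the right endpoint of the support onwards. Fix $\eps\in(0,1/4)$, and let $I$ be the possibly empty interval where $(1-\eps)\theta\le F'\le(1+\eps)\theta$. The density of $\vr_0$ under $\bP^\theta$ decays at rate at least $\eps\theta$ on both sides of $I$. Its standard deviation is thus at most $|I|+C/(\eps\theta)$. By \eqref{eq:tilt}, $|I|\ge c\theta^{\beta-1}$ for all large $\theta$.

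It follows that $\theta_N:=F'(b_N)\to\infty$. Applying the bound on $|I|$ with $\theta=(1\pm2\eps)\theta_N$, we find for large $N$ that
\[
|F'(s)/\theta_N-1|\le4\eps\qquad\text{whenever }|s-b_N|\le c\theta_N^{\beta-1}.
\]
This window is much longer than $1/\theta_N$, and $\eps$ is arbitrary. Hence $Q(u)\sim Q(b_N)\sim\theta_N$ and $Np(u)\to e^{-z}$. Finally, $Q\ge F'$ gives
\[
1\ge p(b_N-c\theta_N^{\beta-1})\ge N^{-1}e^{c'\theta_N^\beta},
\]
so $\theta_N\le CL^{2d-2}$.
\end{proof}

Define the norm
\[
\|\vr\|_{(R)}:=\frac1R\sum_{r=1}^R\max_{\|y\|_\infty=r}|\vr_y|
\]
on functions on $B_R\setminus\{0\}$.

\begin{lemma}[Cost of a high point]\label{lem:transport}
Let $u$ be as in Lemma~\ref{lem:tail} and $\nu=\bP(\cdot\mid\vr_0>u)$. For all $R\ge1$ and every $\Phi$ which is $1$-Lipschitz for $\|\cdot\|_{(R)}$,
\[
|\nu[\Phi]-\bE\Phi|\le CLR^{-1/9}.
\]
Consequently there is a coupling of $\vr\sim\bP$ and $\vr'\sim\nu$ on $B_R\setminus\{0\}$ with $\bE\|\vr-\vr'\|_{(R)}\le CLR^{-1/9}$.
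\end{lemma}

\begin{proof}
The norm is the maximum of $\langle f,\vr\rangle$ over the functions $f=R^{-1}\sum_r\pm\one_{\{y_r\}}$ with $\|y_r\|_\infty=r$. Each such $f$ has $\|f\|_{2_*}^2=R^{-(d-2)/d}\le R^{-1/3}$. So $\Var\langle f,\vr\rangle\le CR^{-1/4}$ by \eqref{eq:heights}.

Write the field on $B_R\setminus\{0\}$ as a linear image of an isotropic log-concave vector. As a function of that vector, $\Phi$ is $CR^{-1/8}$-Lipschitz. By (L3) and \eqref{eq:klartag},
\[
\bE\exp\big(cR^{1/9}|\Phi-\bE\Phi|\big)\le C.
\]
Since $\nu\le CN\bP$, Jensen's inequality gives the first claim. The second is Kantorovich--Rubinstein duality.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

The first limit in \eqref{eq:kal} is Lemma~\ref{lem:tail}. For the second, let $X_x$ be the indicator that the atom of $\Pi_n$ at $x$ lies in $D$. Take $\mathcal N_x=(x+B_R)\cap V_N$ with $R=\lceil L^{30d}\rceil$. We show that the three Stein--Chen errors tend to zero. Below, $u$ and $\nu$ are as in Lemma~\ref{lem:transport}, and $Q=Q(u)$.

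\medskip\noindent\textbf{i. The term $b_1$.} We have $b_1\le CR^d/N\to0$.

\medskip\noindent\textbf{ii. The term $b_2$.} Taking for $u$ the lowest level in $D$, it suffices to show that
\begin{equation}\label{eq:b2}
\sum_{y\in B_R\setminus\{0\}}\nu(\vr_y>u)\to0.
\end{equation}
By Lemma~\ref{lem:reflection}, under $\nu$ the height $\vr_y$ is stochastically decreasing in each $|y_i|$. Hence, if $\|y\|_\infty=r\ge1$,
\[
\nu(\vr_y>u)\le\nu(\vr_{re_1}>u)\le q:=\nu(\vr_{e_1}>u).
\]

We first bound $q$. On the torus, integrate by parts in the direction $\one_{\{0\}}-1/|\T_m|$ and use the symmetry of the $2d$ edges at the origin. This gives
\[
\bE_m\big[U_m'(\vr_0-\vr_{e_1})\,\big|\,\vr_0>u\big]=\frac{1-|\T_m|^{-1}}{2d}\,Q_m(u),
\]
where $Q_m$ is the analogue of $Q$ for $\bP_m$. Applying Lemma~\ref{lem:force} and letting $m\to\infty$, we get $\nu(\vr_0-\vr_{e_1}\le1/4)\le Ce^{-cQ}$. Also $\nu(\vr_0>u+1/4)\le e^{-Q/4}$. Thus
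\begin{equation}\label{eq:q}
q\le Ce^{-cQ}.
\end{equation}

Next consider distant sites. By stochastic monotonicity,
\[
\nu[(\vr_{re_1})_+]\le\nu\Big[\frac1r\sum_{j=1}^r(\vr_{je_1})_+\Big],\qquad\nu[(\vr_{re_1})_-]\le\nu\Big[\frac1r\sum_{j=r}^{2r-1}(\vr_{je_1})_-\Big].
\]
Both averages are $2$-Lipschitz for $\|\cdot\|_{(2r)}$. Moreover $uQ\ge\log(p(0)/p(u))\ge L/2$ for large $N$. So Lemma~\ref{lem:transport} gives
\begin{equation}\label{eq:far}
\nu|\vr_{re_1}|\le C+CLr^{-1/9}\le C+CuQr^{-1/9}.
\end{equation}
As $\nu$ is log-concave, (L2) yields $\nu(\vr_{re_1}>u)\le Ce^{-cu}+Ce^{-cr^{1/9}/Q}$. We combine this with \eqref{eq:q}, using $\max\{u,Q\}\ge\sqrt{L/2}$ and $\max\{Q,r^{1/9}/Q\}\ge r^{1/18}$. The result is
\[
\nu(\vr_y>u)\le Ce^{-c\sqrt L}+\min\big\{q,\,Ce^{-c\|y\|_\infty^{1/18}}\big\}.
\]
By dominated convergence, \eqref{eq:b2} follows once we know that $q\to0$.

If $Q\to\infty$, this is \eqref{eq:q}. Otherwise $Q$ has a finite positive limit and $u\to\infty$. We then propagate along a line, in the spirit of \cite[Claim 12]{CCH}. Suppose that $q\ge q_0>0$ along a subsequence, and put $Y_j=\vr_{je_1}-u$. We claim that $\nu|Y_j|$ is bounded in $N$ for each fixed $j$.

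For $j=0$ this holds because $Q\ge c$. If it holds for $j$, then by stationarity $Y_{j+1}$ is tight under $\nu'=\bP(\cdot\mid\vr_{e_1}>u)$. The measures $\nu$ and $\nu'$ coincide on $\{\vr_0>u,\,\vr_{e_1}>u\}$, which has mass $q$. So $\nu(|Y_{j+1}|\le M)\ge q_0/2$ for some $M$ independent of $N$, and (L2) bounds $\nu|Y_{j+1}|$. This proves the claim. Hence $\nu|\vr_{je_1}|\ge u-O(1)$ for each fixed $j$, which contradicts \eqref{eq:far} when $j$ is large.

\medskip\noindent\textbf{iii. The term $b_3$.} Each $X_x$ is a linear combination, with boundedly many terms, of indicators $\one_{\{\vr_x>u\}}$. By stationarity and Jensen's inequality, it suffices to find for each such level some $r\le R$ for which
\[
Z:=\frac{\bP(\vr_0>u\mid\vr_y,\ \|y\|_\infty\ge r)}{p(u)}
\]
satisfies $\bE|Z-1|\to0$.

Put $\eps=L^{-2d}$, so that $LR^{-1/9}=o(\eps)$. By Lemma~\ref{lem:transport} and Markov's inequality, there are $r\le R$ and a coupling such that $|\vr_y-\vr'_y|\le\eps$ on the whole sphere $\|y\|_\infty=r$, with probability $1-o(1)$.

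By the Gibbs property, $Z=\pi_u(\vr)/p(u)$. Here $\pi_u$ is the probability of $\{\vr_0>u\}$ under the Gibbs kernel with the given boundary values on this sphere. Since $U$ is convex, the Gibbs weight is log-supermodular, so $\pi_u$ is nondecreasing in the boundary values \cite{KR}. Since the interaction involves only gradients, $\pi_u(\vr+\eps)=\pi_{u-\eps}(\vr)$. Hence $\pi_u(\vr')\le\pi_{u-\eps}(\vr)$ with probability $1-o(1)$.

Let $\chi(t)=t/(1+t)$, which is increasing, bounded and $1$-Lipschitz on $\R_+$. On the sphere, $\nu$ has density $Z$ with respect to $\bP$. Therefore
\[
\bE[Z\chi(Z)]=\bE\,\chi\Big(\frac{\pi_u(\vr')}{p(u)}\Big)\le\bE\,\chi\Big(\frac{\pi_{u-\eps}(\vr)}{p(u)}\Big)+o(1)\le\bE\chi(Z)+\frac{p(u-\eps)}{p(u)}-1+o(1).
\]
By Lemma~\ref{lem:tail}, $p(u-\eps)/p(u)\le e^{\eps Q}\to1$. Since $\bE Z=1$, the Cauchy--Schwarz inequality now gives
\[
\frac14\big(\bE|Z-1|\big)^2\le\bE\frac{(Z-1)^2}{2(1+Z)}=\bE[(Z-1)\chi(Z)]\le o(1).
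\]
Thus $b_3\to0$. This proves \eqref{eq:kal} and the theorem.\qed

\begin{thebibliography}{99}\small
\bibitem{AGG} R.~Arratia, L.~Goldstein and L.~Gordon. Two moments suffice for Poisson approximations: the Chen--Stein method. \emph{Ann. Probab.} 17 (1989).
\bibitem{BL} D.~Bakry and M.~Ledoux. L\'evy--Gromov's isoperimetric inequality for an infinite dimensional diffusion generator. \emph{Invent. Math.} 123 (1996).
\bibitem{BK} K.~Balasubramanian and S.~Kasiviswanathan. A dimension-free bound on the Poincar\'e constant of isotropic log-concave measures. arXiv:2610.07728.
\bibitem{BHJ} A.~D.~Barbour, L.~Holst and S.~Janson. \emph{Poisson Approximation}. Oxford University Press, 1992.
\bibitem{BW} D.~Belius and W.~Wu. Maximum of the Ginzburg--Landau fields. \emph{Ann. Probab.} 48 (2020).
\bibitem{Ber} S.~M.~Berman. Limit theorems for the maximum term in stationary sequences. \emph{Ann. Math. Statist.} 35 (1964).
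\bibitem{BKL} P.~Bizeul, B.~Klartag and J.~Lehec. Presenting a proof of the Kannan--Lov\'asz--Simonovits conjecture. arXiv:2610.05474.
\bibitem{BLL} H.~J.~Brascamp, E.~H.~Lieb and J.~L.~Lebowitz. The statistical mechanics of anharmonic lattices. \emph{Bull. Inst. Internat. Statist.} 46 (1975).
\bibitem{BGVV} S.~Brazitikos, A.~Giannopoulos, P.~Valettas and B.-H.~Vritsiou. \emph{Geometry of Isotropic Convex Bodies}. AMS, 2014.
\bibitem{BFL} J.~Bricmont, J.-R.~Fontaine and J.~L.~Lebowitz. Surface tension, percolation, and roughening. \emph{J. Stat. Phys.} 29 (1982).
\bibitem{BCS} S.~Buchholz, C.~Cotar and F.~Schweiger. Gradient Gibbs measures with non-convex potentials and the universality class of the Gaussian free field. arXiv:2608.14526.
\bibitem{CCHa} A.~Chiarini, A.~Cipriani and R.~S.~Hazra. Extremes of the supercritical Gaussian free field. \emph{ALEA} 13 (2016).
\bibitem{CCH} A.~Chiarini, A.~Cipriani and R.~S.~Hazra. Extremes of some Gaussian random interfaces. \emph{J. Stat. Phys.} 165 (2016); arXiv:1509.08903.
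\bibitem{Choi} H.~Choi. \emph{Central limit theory and extremes of random fields}. PhD thesis, University of North Carolina, 2002.
\bibitem{CFM} D.~Cordero-Erausquin, M.~Fradelizi and B.~Maurey. The (B) conjecture for the Gaussian measure of dilates of symmetric convex sets and related problems. \emph{J. Funct. Anal.} 214 (2004).
\bibitem{CD} C.~Cotar and J.-D.~Deuschel. Decay of covariances, uniqueness of ergodic component and scaling limit for a class of $\nabla\phi$ systems with non-convex potential. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 48 (2012).
\bibitem{Dar} P.~Dario. Upper bounds on the fluctuations for a class of degenerate convex $\nabla\phi$-interface models. arXiv:2302.00547.
\bibitem{Kal} O.~Kallenberg. \emph{Random Measures}. Akademie-Verlag, 1983.
\bibitem{KR} S.~Karlin and Y.~Rinott. Classes of orderings of measures and related correlation inequalities I. \emph{J. Multivariate Anal.} 10 (1980).
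\bibitem{K09} B.~Klartag. A Berry--Esseen type inequality for convex bodies with an unconditional basis. \emph{Probab. Theory Related Fields} 145 (2009).
\bibitem{K23} B.~Klartag. Logarithmic bounds for isoperimetry and slices of convex sets. \emph{Ars Inven. Anal.} (2023), Paper No.~4.
\bibitem{LM} J.~Li and S.~Muirhead. The maximum of a strongly correlated Gaussian process. arXiv:2605.20700.
\bibitem{MP} A.~Magazinov and R.~Peled. Concentration inequalities for log-concave distributions with applications to random surface fluctuations. \emph{Ann. Probab.} 50 (2022).
\bibitem{MMS} A.~Messager and S.~Miracle-Sol\'e. Correlation functions and boundary conditions in the Ising ferromagnet. \emph{J. Stat. Phys.} 17 (1977).
\bibitem{MiP} P.~Mi{\l}o\'s and R.~Peled. Delocalization of two-dimensional random surfaces with hard-core constraints. \emph{Comm. Math. Phys.} 340 (2015).
\bibitem{MY} Y.~Mittal and D.~Ylvisaker. Limit distributions for the maxima of stationary Gaussian processes. \emph{Stochastic Process. Appl.} 3 (1975).
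\bibitem{Sel} M.~Sellke. Localization of random surfaces with monotone potentials and an FKG-Gaussian correlation inequality. arXiv:2402.18737.
\bibitem{Tho} E.~Thoma. Thermodynamic and scaling limits of the non-Gaussian membrane model. arXiv:2112.07584.
\end{thebibliography}

\end{document}
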